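# Monodromy of the boundary Casimir connection for arbitrary symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodish and Kalmykov attached a flat connection to each split symmetric pair and conjectured that its monodromy is the ιquantum Weyl group action. This was known for $\mathfrak{so}_m\subset\mathfrak{sl}_m$. We prove it in all types. We also extend the connection to every symmetric pair and identify its monodromy with the relative braid group action, both for a formal parameter and for every $q$ that is not a root of unity. The rank one quasi $K$-matrices appear as Stokes matrices.

## 1. Introduction

The Casimir connection of a complex semisimple Lie algebra $\mathfrak g$ is a flat connection on the regular part of a Cartan subalgebra. Toledano Laredo proved that its monodromy is Lusztig's quantum Weyl group action [TL16].

Bodish and Kalmykov found a *boundary* analog of this connection for a split symmetric pair $\mathfrak k\subset\mathfrak g$. They proved that it is flat and conjectured that its monodromy is the ιquantum Weyl group action [BK, Theorem 8.7 and Conjecture 8.10]. Bodish and Motorin proved the conjecture for $\mathfrak{so}_m\subset\mathfrak{sl}_m$ by Howe duality, and asked whether the connection exists for more general pairs [BM, Theorem 1.2 and Question 1.4]. We remove the splitness hypothesis and determine the monodromy for every pair.

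Throughout, $\mathbf i=\sqrt{-1}$ and $q=e^{-\pi\mathbf ih}$. The parameter $h$ is formal unless stated otherwise.

### 1.1. Boundary Casimir connection

Let $\mathfrak k=\mathfrak g^\theta$ for any involution $\theta$. Let $\mathfrak a$ be a Cartan subspace, with restricted roots $\Sigma$, root spaces $\mathfrak g^\beta$ and relative Weyl group $W^\circ$. Write $C_\beta\in U\mathfrak k$ for the Casimir element of the subspace $\mathfrak k\cap(\mathfrak g^\beta\oplus\mathfrak g^{-\beta})$, and set
$$\nabla=d-h\sum_{\beta\in\Sigma_+}C_\beta\,d\log\beta .$$
For a split pair, this is the connection of [BK] up to rescaling the parameter.

On the quantum side, Letzter's coideal subalgebra $U^\imath_h\subset U_h\mathfrak g$ deforms $U\mathfrak k$. The relative braid group operators of Wang and Zhang [WZ23] are $\mathbf T_i=\Upsilon_iT_{r_i}$, the product of a rank one quasi $K$-matrix and a Lusztig operator. Conventions are fixed in Section 2.

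**Theorem 1.1** (Proposition 3.1, Sections 6.2 and 7.2). *Let $\mathfrak k\subset\mathfrak g$ be any symmetric pair.*

1. *The connection $\nabla$ is flat. Its monodromy defines operators $\sigma_i$ which represent the braid group of $W^\circ$.*
2. *There is an algebra isomorphism $\phi:U\mathfrak g[[h]]\to U_h\mathfrak g$, equal to the identity modulo $h$, such that*
$$\phi(U\mathfrak k[[h]])=U_h^\imath\qquad\text{and}\qquad\phi(\sigma_i)=\mathbf T_i\quad\text{for all }i.$$
*The second equality holds on every finite-dimensional $\mathfrak g$-module.*
3. *Let $h\in\mathbb C\setminus\mathbb Q$, so that $q$ is not a root of unity. The monodromy representation on a finite-dimensional $\mathfrak g$-module $V$ is isomorphic to the action of the $\mathbf T_i$ on the $U_q\mathfrak g$-module with the same character.*

### 1.2. Split pairs

For $\mathfrak{so}_2\subset\mathfrak{sl}_2$, put $b=f-e=\mathbf iN$. Then $\nabla=d-\frac h2N^2\,d\log\alpha$. A half-turn followed by the boundary reflection $\exp(\pi b/2)$ gives $\mathbf i^Nq^{-N^2/2}$. In higher rank, this formula holds at all walls simultaneously.

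**Theorem 1.2** (Section 7.1). *Let the pair be split, and put $b_i=f_i-e_i$. Let $P_i\in U\mathfrak k[[h]]$ be the regularized parallel transport of $\nabla$ to the $i$-th wall, and put $N_i=-\mathbf iP_i^{-1}b_iP_i$. Then*
$$B_i\mapsto \mathbf i\,q_i^{-1/2}\,\frac{q_i^{N_i}-q_i^{-N_i}}{q_i-q_i^{-1}}$$
*is an isomorphism $U^\imath_h\to U\mathfrak k[[h]]$, and $\sigma_i=\mathbf i^{N_i}q_i^{-N_i^2/2}$ on every finite-dimensional $\mathfrak k$-module. On integral eigenvalues of $N_i$ this is the ιquantum Weyl group operator. In particular, the conjecture of Bodish and Kalmykov holds.*

*If the $b_i$ act on a module with eigenvalues in $\mathbf i\mathbb Q$, the same formulas give a module structure and the monodromy for every $h\in\mathbb C\setminus\mathbb Q$.*

Theorem 1.2 includes spin representations, which do not occur in $\mathfrak g$-modules. We do not treat nonzero rational $h$.

### 1.3. Fusion operators and Stokes matrices

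We use the connection matrices of the ordinary and boundary KZ equations with an irregular singularity.

The ordinary one, its twist equation and its behavior near a wall are due to Toledano Laredo [TL16]. For the relation between Stokes data and quantum groups, see also [Bo, TLX]. The boundary equation is an irregular version of the cyclotomic KZ equation of [EE]. Xu studied it for $\mathfrak{so}_n\subset\mathfrak{gl}_n$ in [Xu1]. He stated its twist equation and anticipated a relation with the quantum symmetric pair and its braid group action. The monodromy of the cyclotomic KZ equation itself is compared with Letzter's coideals in [DNTY].

We prove the analytic statements we need, since our dynamical parameter may be singular. The main new step identifies the boundary Stokes matrix with $\Upsilon_i$ in every rank one type. This realizes the formula $\mathbf T_i=\Upsilon_iT_{r_i}$ analytically, as asked in [BM, Question 1.5].

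### 1.4. Structure of the paper

Section 2 fixes notation, and Section 3 introduces the connection. Section 4 studies the fusion operators. In Section 5 we recover the quantum group from the ordinary fusion operator. In Section 6 we recover the coideal from the boundary one and compute the monodromy. Section 7 treats split pairs and numerical parameters. The estimates are collected in Appendix A.

## 2. Lie theory notation

### 2.1. Roots and generators

Let $\mathfrak h\subset\mathfrak g$ be a Cartan subalgebra, with Chevalley generators $e_j,f_j$ and fundamental weights $\varpi_j$ for $j\in I$. Normalize the invariant form by $(\alpha_j,\alpha_j)=2d_j$, with $d_j=1$ for short roots, and use it to identify $\mathfrak h^*$ with $\mathfrak h$. For a nondegenerate subspace $\mathfrak u$ with dual bases $x_a,x^a$, put
$$C(\mathfrak u)=\sum x_ax^a,\qquad \Omega_{\mathfrak u}=\sum x_a\otimes x^a.$$

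Let $\omega$ be the Chevalley involution $e_j\leftrightarrow-f_j$. The elements $\tilde s_j=\exp(-e_j)\exp(f_j)\exp(-e_j)$ of the simply connected group $\mathbf G$ define lifts $\tilde w$ of Weyl group elements. For $D\subset I$, write $\mathfrak g_D\supset\mathfrak h$ for the Levi subalgebra and $w_D$ for its longest element.

### 2.2. Satake diagrams

Fix a Satake diagram $(I=I_\bullet\sqcup I_\circ,\tau)$, as in [Ko, §2]. Put $w_\bullet=w_{I_\bullet}$, and let $\nu$ be half the sum of the positive coroots of $I_\bullet$. Call $k\in I_\circ$ *odd* if $\alpha_k(2\nu)$ is odd; this forces $\tau k\ne k$. Put
$$s=\exp\Big(\frac{\pi\mathbf i}2\sum_k(\varpi^\vee_k-\varpi^\vee_{\tau k})\Big),\qquad\theta=\operatorname{Ad}(s\tilde w_\bullet)\circ\tau\circ\omega,$$
where the sum runs over representatives of the odd $\tau$-orbits. Every involution is conjugate to one of this form.

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the eigenspace decomposition, $\mathfrak t=\mathfrak h\cap\mathfrak k$ and $\mathfrak a=\mathfrak h\cap\mathfrak p$. The centralizer of $\mathfrak a$ is $\mathfrak l=\mathfrak g_{I_\bullet}=\mathfrak m\oplus\mathfrak a$, where $\mathfrak m=\mathfrak l\cap\mathfrak k$. Our base point $\mu\in\mathfrak a$ is given by $\alpha_k(\mu)=1$ for all $k\in I_\circ$.

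For $i\in I_\circ$, put
$$I_i=I_\bullet\cup\{i,\tau i\},\qquad\mathfrak g_i=\mathfrak g_{I_i},\qquad\mathfrak k_i=\mathfrak k\cap\mathfrak g_i,\qquad r_i=w_{I_i}w_\bullet .$$
We use the following standard facts.

- The positive restricted roots of $\mathfrak g_i$ are $\bar\alpha_i=\alpha_i|_{\mathfrak a}$ and possibly $2\bar\alpha_i$.
- The element $r_i$ commutes with $w_\bullet$ and $\tau$, permutes the black simple roots, and acts on $\mathfrak a$ as the reflection in $\bar\alpha_i$.
- The $\tilde r_i$ satisfy the braid relations of $W^\circ$.
- The algebra $\mathfrak k_i$ is generated by $\mathfrak m$ and the $f_k+\theta f_k$ with $k\in\{i,\tau i\}$.

Moreover, $\tilde r_i\in K=\mathbf G^\theta$. Indeed, $\tilde r_i$ is fixed by $\omega$, $\tau$ and $\operatorname{Ad}\tilde w_\bullet$. It also fixes $\varpi_k^\vee-\varpi_{\tau k}^\vee$ for odd $k$. This is clear if $k\notin I_i$. Otherwise the component of $k$ in $I_i$ has type AIV, and $w_{I_i}$ acts on it as $-\tau$.

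### 2.3. Quantum symmetric pairs

We follow [Lu]. Put $q_j=q^{d_j}$, $K_\lambda=q^\lambda$ and $K_j=K_{\alpha_j}$. The coproduct of $U_h\mathfrak g$ is
$$E_j\mapsto E_j\otimes1+K_j\otimes E_j,\qquad F_j\mapsto F_j\otimes K_j^{-1}+1\otimes F_j.$$
Let $T_j=T'_{j,-1}$ be Lusztig's operator on finite-dimensional modules. It reduces to $\tilde s_j$ modulo $h$.

Let $U_h\mathfrak m$ be the closed subalgebra generated by $\mathfrak t$ and the $E_j,F_j$ with $j\in I_\bullet$. For $k\in I_\circ$, put $\beta_k=w_\bullet\alpha_{\tau k}=-\theta\alpha_k$ and
$$Y_k=T_{w_\bullet}^{-1}E_{\tau k}T_{w_\bullet}K_k^{-1},\qquad\varsigma_k=-\alpha_k(s)\,q^{-(\alpha_k,\alpha_k+\beta_k)/2},\qquad B_k=F_k+\varsigma_kY_k.$$
Here $\alpha_k(s)$ is the value of the root character. Thus $B_k\equiv f_k+\theta f_k$ modulo $h$. The algebra $U_h^\imath$ is the closed subalgebra generated by $U_h\mathfrak m$ and the $B_k$. We need two facts about it.

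First, by [Ko, proof of Proposition 5.2], for any scalar $c$ the coproduct of $F_k+cY_k$ lies in
$$(F_k+cY_k)\otimes K_k^{-1}+U_h\mathfrak m\otimes U_h\mathfrak g_i,\qquad k\in\{i,\tau i\}.\tag{2.1}$$

Second, by [AV] and [WZ23, §3], there is a unique series $\Upsilon_i=1+\sum_{\beta>0}\Upsilon_{i,\beta}$ with the following properties. Each $\Upsilon_{i,\beta}$ has weight $\beta$ and lies in the $\mathbb C(q^{1/2})$-algebra generated by the $E_j$ with $j\in I_i$. The series commutes with $U_h\mathfrak m$, and
$$B_k\Upsilon_i=\Upsilon_i\big(F_k+\varsigma_{\tau k}K_kT_{w_\bullet}E_{\tau k}T_{w_\bullet}^{-1}\big),\qquad k\in\{i,\tau i\}.\tag{2.2}$$
Since $\Upsilon_i$ commutes with $\mathfrak t$, the operator $\Upsilon_i-1$ strictly raises the eigenvalues of $\mu$.

**Definition 2.1.** The *relative braid group operator* is $\mathbf T_i=\Upsilon_iT_{r_i}$.

*Remark 2.2.* If there are no odd nodes, for instance if the pair is quasi-split, then $\varsigma$ is the distinguished parameter of [WZ23] and $\mathbf T_i$ is their $\mathbf T'_{i,-1}$. Their operators on modules assume $\varsigma_k=\varsigma_{\tau k}$. At an odd node we have $\varsigma_k=-\varsigma_{\tau k}$, so that $U_h^\imath$ specializes to $U\mathfrak k$, and we take their formula as the definition.

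## 3. Boundary Casimir connection

**Proposition 3.1.** *The connection $\nabla$ is flat, and $\operatorname{Ad}\tilde r_i(C_\beta)=C_{r_i\beta}$.*

*Proof.* The second claim holds because $\tilde r_i\in K$.

For the first, consider a codimension two intersection of root hyperplanes. Let $\Sigma'_+$ be the set of positive restricted roots vanishing on it, and let $\mathfrak k'$ be its centralizer in $\mathfrak k$. By Kohno's criterion [TL02, Lemma 2.1], it suffices to show that each $C_\gamma$ with $\gamma\in\Sigma'_+$ commutes with
$$\sum_{\beta\in\Sigma'_+}C_\beta=C(\mathfrak k')-C(\mathfrak m).$$
This holds because $C_\gamma$ lies in $U\mathfrak k'$ and commutes with $\mathfrak m$. ∎

Write $\operatorname{Hol}(\eta)$ for the parallel transport of $d-h\eta$ along a path. We regularize it with the operation $\operatorname{Lim}$ of Appendix A. This operation takes the constant term in $\log R$ as $R\to\infty$. It is multiplicative and sends $R^{hX}$ to $1$.

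Define $\mu^i\in\mathfrak a$ by $\alpha_k(\mu^i)=0$ for $k\in I_i$ and $\alpha_k(\mu^i)=1$ otherwise. Put $\mu_t=\mu^i+t(\mu-\mu^i)$. Let $P_i$ be the $\operatorname{Lim}$ of the transport of $\nabla$ along $\mu_t$ from $t=1$ to $t=1/R$.

Let $Q_i$ be defined in the same way, with $C_\beta$ replaced by $\frac12C(\mathfrak g^\beta\oplus\mathfrak g^{-\beta})$. It commutes with $\mathfrak l$ and is fixed by $\omega$.

**Definition 3.2.** The *monodromy operator* $\sigma_i$ is the transport of $\nabla$ from $\mu$ to $r_i\mu$, by a positive half-turn around the $i$-th wall, followed by $\tilde r_i$.

By Proposition 3.1 and Brieskorn's theorem [Br], the $\sigma_i$ represent the braid group $\pi_1(\mathfrak a^{\rm reg}/W^\circ)$. This proves Theorem 1.1(1).

Deform the path so that it follows $\mu_t$ to $t=1/R$, makes a small half-turn, and returns along the reflected segment. The residue at the wall is $C(\mathfrak k_i)-C(\mathfrak m)$, and $e^{\pi\mathbf ih}=q^{-1}$. Taking $\operatorname{Lim}$ gives
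$$\sigma_i=P_i^{-1}\,\tilde r_i\,q^{C(\mathfrak m)-C(\mathfrak k_i)}\,P_i.\tag{3.1}$$

## 4. Ordinary and boundary fusion

### 4.1. Fusion operators

Let $D$ be $I_\bullet$, $I_i$ or $I$, and put $\Omega=\Omega_{\mathfrak g_D}$. We treat two cases together.

| case | $\mathfrak s$ | $c$ | $\Omega^\theta$ | real parameter $\xi$ |
|---|---|---|---|---|
| boundary | $\mathfrak k\cap\mathfrak g_D$ | $C(\mathfrak s)$ | $(1\otimes\theta)\Omega$ | in $\mathfrak a$ |
| ordinary | $\mathfrak g_D$ | $\frac12C(\mathfrak s)$ | $0$ | in $\mathfrak h$ |

Let $\Delta$ be the cocommutative coproduct, and put
$$A=\Delta(c)-c\otimes1=\Omega+\Omega^\theta+1\otimes c\in U\mathfrak s\otimes U\mathfrak g_D.$$
Write $X[z]=e^{\mathbf iz\operatorname{ad}\xi}X$, where $\xi$ acts on the last tensor factor of $X$. A prime denotes the corresponding object for the centralizer $\mathfrak g'$ of $\xi$ in $\mathfrak g_D$. The part of $A$ of $\xi$-weight zero in the last factor is
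$$A_0=A'+\tfrac12\,1\otimes\big(C(\mathfrak g_D)-C(\mathfrak g')\big).$$
In the boundary case, this follows by expanding $c$ in vectors $x+\theta x$, with $x$ an eigenvector of $\operatorname{ad}\xi$.

**Definition 4.1.** The *boundary fusion operator* $G_D(\xi)$ is $\operatorname{Lim}\operatorname{Hol}(A[z]\,d\log z)$, taken along $[1/R,R]$. The *ordinary fusion operator* $J_D(\xi)$ is defined by the same formula in the ordinary case.

They exist by Lemma A.2. They depend only on $\operatorname{ad}\xi|_{\mathfrak g_D}$, commute with $\Delta(\mathfrak s')$, and are natural under automorphisms of the data.

In the ordinary case the central term $1\otimes c$ does not affect $\operatorname{Lim}$. Hence $J_D(-\xi)=J_D(\xi)_{21}$, and applying the counit $\varepsilon$ to either factor of $J_D$ gives $1$. The next three propositions hold in both cases, with $G=J$ in the ordinary one.

### 4.2. Stokes matrix

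**Proposition 4.2.** *We have $G(-\xi)\,q^{-A}\,G(\xi)^{-1}=q^{-A_0}S$, where $S-1$ has only negative $\xi$-weights in the last factor.*

*Proof.* Call the left side $M$. Go from $R$ to $-R$ along the real axis, passing above $0$ on a half-circle of radius $1/R$. The $\operatorname{Lim}$ of the transport is $M$.

Fix $y\ge2$, and deform the path to $R\to R+\mathbf iy\to-R+\mathbf iy\to-R$. The vertical sides contribute $1+O(1/R)$. On the horizontal side, the form is obtained from $A[\operatorname{Re}z]\,d\log z$ by applying $e^{-y\operatorname{ad}\xi}$. Lemma A.2 therefore gives
$$e^{y\operatorname{ad}\xi}(q^{A_0}M)=1+O(y^{-1}\log^Ny)$$
in each order of $h$. Let $y\to\infty$. ∎

### 4.3. Twist equation

Number three tensor factors $0,1,2$. Let $\Psi$ be the $\operatorname{Lim}$ of the transport of
$$A_{01}\,d\log w+\Omega_{12}\,d\log(1-w)+\Omega^\theta_{12}\,d\log(1+w)$$
from $w=1/R$ to $w=1-1/R$. It commutes with the diagonal action of $\mathfrak s$. In the ordinary case it is the KZ associator $\Phi$.

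**Proposition 4.3.** *With $G_{01,2}=(\Delta\otimes1)G$ and $G_{0,12}=(1\otimes\Delta)G$, we have*
$$\Psi'\,G_{0,1}\,G_{01,2}=J_{1,2}\,G_{0,12}\,\Psi.$$

*Proof.* On $0<z_1<z_2$, consider
$$A_{01}\,d\log z_1+A_{02}\,d\log z_2+\Omega_{12}\,d\log(z_2-z_1)+\Omega^\theta_{12}\,d\log(z_2+z_1).$$
The sum of the residues is the iterated coproduct of $c$ minus $c\otimes1\otimes1$. It commutes with each residue, so the form has zero wedge square.

Let $\eta$ be the conjugate of this form by $\exp\big(\mathbf i(z_1\xi^{(1)}+z_2\xi^{(2)})\big)$. Note that $\Omega$ commutes with $\xi^{(1)}+\xi^{(2)}$, and $\Omega^\theta$ commutes with $\xi^{(1)}-\xi^{(2)}$. Hence each term $X\,d\log\ell$ becomes $X[\ell]\,d\log\ell$. Thus $\eta$ is closed and $d-h\eta$ is flat.

In the coordinates $(x,y)=(z_1,z_2-z_1)$, consider two piecewise linear paths from $(R^{-2},R^{-1})$ to $(R^2,R)$. The table lists $\eta$ on their edges, up to negligible forms in the sense of Appendix A.

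| edge | form | $\operatorname{Lim}\operatorname{Hol}$ |
|---|---|---|
| $(R^{-2},R^{-1})\to(R^{-2},R^2)$ | $(\Delta\otimes1)(A[y])\,d\log y$ | $G_{01,2}$ |
| $(R^{-2},R^2)\to(R,R^2)$ | $A_{01}[x]\,d\log x$ | $G_{0,1}$ |
| $(R,R^2)\to(R^2,R)$ | each $X[\ell]$ replaced by its weight zero part | $\Psi'$ |
| $(R^{-2},R^{-1})\to(R^{-1},R^{-2})$ | each $X[\ell]$ replaced by $X$ | $\Psi$ |
| $(R^{-1},R^{-2})\to(R^2,R^{-2})$ | $\big((1\otimes\Delta)(A[x])-\Omega_{12}\big)\,d\log x$ | $G_{0,12}$ |
| $(R^2,R^{-2})\to(R^2,R)$ | $\Omega_{12}[y]\,d\log y$ | $J_{1,2}$ |

On the third edge, each $\ell$ is monotone and at least $R$, so the oscillating terms are negligible. On the other edges, the discarded form has total variation $O(R^{-1}\log R)$.

On the third and fourth edges $z_2$ is constant, and we take $w=z_1/z_2$. The extra terms $A_0-A'$ on the third edge and $-\Omega_{12}$ on the fifth commute with the rest of the form. They contribute only powers of $R$.

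The two paths have the same transport, so Lemma A.1 gives the result. ∎

### 4.4. Factorization at a wall

**Proposition 4.4.** *We have*
$$(P_i\otimes Q_i)\,G_I(\mu)=G_{I_i}(\mu)\,G_I(\mu^i)\,\Delta(P_i),$$
$$(Q_i\otimes Q_i)\,J_I(\mu)=J_{I_i}(\mu)\,J_I(\mu^i)\,\Delta(Q_i).$$

*Proof.* Put $c_\beta=C_\beta$ in the boundary case and $c_\beta=\frac12C(\mathfrak g^\beta\oplus\mathfrak g^{-\beta})$ in the ordinary one. Then $A=A^{\mathfrak l}+\sum_{\beta>0}A_\beta$, where $A^{\mathfrak l}$ is the element $A$ for $\mathfrak l$ and $A_\beta=\Delta(c_\beta)-c_\beta\otimes1$. Decompose $A_\beta=\sum_nA_{\beta,n}$, where $A_{\beta,n}$ has $\mathfrak a$-weight $n\beta$ in the last factor. In both cases
$$A_{\beta,0}=\tfrac12\,1\otimes C(\mathfrak g^\beta\oplus\mathfrak g^{-\beta}).$$

Regard $\beta=\beta(\mu_t)$ as a function of $t$. Conjugating $A\,d\log z+\sum\Delta(c_\beta)\,d\log\beta$ by $1\otimes e^{\mathbf iz\mu_t}$ gives
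$$\eta=A^{\mathfrak l}\,d\log z+\sum_\beta(c_\beta\otimes1)\,d\log\beta+\sum_{\beta,n}e^{\mathbf inz\beta}A_{\beta,n}\,d\log(z\beta).$$
This form is closed, and $\eta\wedge\eta=0$ because $A$ commutes with $\Delta(U\mathfrak s)$. We compute its transport around the rectangle $R^{-1}\le z\le R^3$, $R^{-2}\le t\le1$.

- The side $t=1$ gives $G_I(\mu)$.
- On the side $z=R^3$ we have $z\beta\ge R$, so the terms with $n\ne0$ are negligible. For decreasing $t$, this side gives $P_i\otimes Q_i$.
- On the side $z=R^{-1}$ the exponentials are $1+O(1/R)$. For decreasing $t$, this side gives $\Delta(P_i)$.
- On the side $t=R^{-2}$, for $z\le R$, we may replace $\mu_t$ by $\mu^i$. This part gives $G_I(\mu^i)$.
- On the same side, for $z\ge R$, the terms with $n\ne0$ and $\beta(\mu^i)>0$ are negligible. What remains is the form defining $G_{I_i}(\mu)$ in the variable $tz\in[R^{-1},R]$, plus the commuting term $\frac12\,1\otimes(C(\mathfrak g)-C(\mathfrak g_i))\,d\log z$. This part gives $G_{I_i}(\mu)$.

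In the ordinary case, read $Q_i$ for $P_i$. Flatness now gives both identities. ∎

## 5. The quantum group from ordinary fusion

Put
$$\mathsf J_D=J_{I_\bullet}(\nu)\,J_D(\mu),\qquad\Delta_D=\operatorname{Ad}(\mathsf J_D)\circ\Delta,\qquad H_D=(U\mathfrak g_D[[h]],\Delta_D).$$
The element $J_D(\mu)$ commutes with $\Delta(\mathfrak l)$, and the associator of $\mathfrak h$ is $1$. Two applications of Proposition 4.3 therefore give
$$\mathsf J_{0,1}\mathsf J_{01,2}=\mathsf J_{1,2}\mathsf J_{0,12}\Phi.$$
By [Dr], $(U\mathfrak g_D[[h]],\Delta,\Phi,q^{-\Omega})$ is a quasitriangular quasi-bialgebra. Hence $H_D$ is a quasitriangular bialgebra with
$$\mathcal R=\mathsf J_{21}\,q^{-\Omega}\,\mathsf J^{-1}.$$
The elements of $\mathfrak h$ are primitive in $H_D$. Since $(\omega\otimes\omega)\mathsf J=\mathsf J_{21}$, the involution $\omega$ reverses the coproduct.

Order weights $\lambda$ lexicographically by $(\lambda(\mu),\lambda(\nu))$. Call a two-tensor $X$ *unitriangular* if it has total weight zero and $X-1$ has only negative weights in the second factor. Proposition 4.2, applied to $\mu$ and then to $\nu$, shows that $q^{\Omega_{\mathfrak h}}\mathcal R$ is unitriangular.

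### 5.1. Generators

We read the generators off from $\mathcal R$. This is the usual $L$-operator method, applied to Stokes matrices in [Xu2].

**Proposition 5.1.** *There are unique elements $E_j\equiv e_j$ of weight $\alpha_j$, for $j\in D$, such that $E_j$ and $F_j=-q_j^{-1}\omega(E_j)$ define a bialgebra isomorphism $U_h\mathfrak g_D\to H_D$ which is the identity on $\mathfrak h$.*

*Proof.* We repeatedly use the following observation. If $\Delta_D(x)=x\otimes a+b\otimes x$ with $a\equiv b\equiv1$, then the lowest nonzero coefficient of $x$ is primitive, and so lies in $\mathfrak g_D$.

Evaluate the second factor of $\mathcal R$ in the irreducible module of highest weight $\varpi_j$. Let $v_0$ be the highest vector and $v_1=f_jv_0$. All other weights are lower than that of $v_1$. Denote the matrix entries by $\ell_{ab}\in H_D$. Triangularity and $(\Delta_D\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23}$ give
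$$\Delta_D(\ell_{10})=\ell_{10}\otimes K_{\varpi_j}^{-1}+K^{-1}_{\varpi_j-\alpha_j}\otimes\ell_{10}.$$
We have $\mathcal R_{21}\mathcal R=\mathsf Jq^{-2\Omega}\mathsf J^{-1}$. Together with triangularity, this determines $\mathcal R$ to first order and gives $\ell_{10}=2\pi\mathbf ihd_je_j+O(h^2)$.

Thus a multiple $E_j\equiv e_j$ of $h^{-1}\ell_{10}K_{\varpi_j}$ has the required coproduct. Applying $\omega$ shows that $F_j$ does too.

The quantum Serre elements are skew-primitive, as are the commutators $[E_j,F_k]$; see [Ja, Chapter 4]. The weights of the Serre elements, and of the commutators with $j\ne k$, are not weights of $\mathfrak g_D$. By the observation, these elements vanish.

It remains to treat $[E_j,F_j]$. Subtract from it a scalar multiple of $(K_j-K_j^{-1})/(q_j-q_j^{-1})$. We can arrange that the remainder $x$ either vanishes or has lowest coefficient $y\in\mathfrak h\setminus\mathbb C\alpha_j$. Suppose the latter holds, in order $h^n$. We have
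$$(\Delta_D-\Delta_D^{\rm op})x=(K_j-K_j^{-1})\otimes x-x\otimes(K_j-K_j^{-1}).$$
The left side is $O(h^{n+2})$, because $y$ is primitive in $H_D$ and $\Delta_D\equiv\Delta$. The coefficient of $h^{n+1}$ on the right is a nonzero multiple of $\alpha_j\wedge y$. This is a contradiction, so $x=0$.

Rescaling $E_j$ by a series congruent to $1$ gives the last relation. The resulting homomorphism is an isomorphism modulo $h$, and hence an isomorphism.

Finally, by the observation, the weight and coproduct of $E_j$ determine it up to a scalar. The relation for $[E_j,F_j]$ fixes that scalar. ∎

Uniqueness has three consequences.

**(a)** We have $\tau(E_j)=E_{\tau j}$, because $\tau$ fixes $\mathsf J_D$ and commutes with $\omega$.

**(b)** The black generators do not depend on $D$, since $H_{I_\bullet}\subset H_D$ is a sub-bialgebra. The center of $\mathfrak l$ does not contribute to $J_{I_\bullet}(\nu)$. So the same construction for $[\mathfrak l,\mathfrak l]$ shows that they lie in $U[\mathfrak l,\mathfrak l][[h]]$. Thus $U_h\mathfrak m=U\mathfrak m[[h]]$.

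**(c)** The map $\iota_i=\operatorname{Ad}Q_i^{-1}:H_{I_i}\to H_I$ sends $E_j,F_j$ to $E_j,F_j$. Indeed, it is a bialgebra map by Proposition 4.4, since $Q_i$ commutes with $\mathfrak l$ and $J_I(\mu^i)$ commutes with $\Delta(\mathfrak g_i)$. It also commutes with $\omega$.

### 5.2. Quantum Weyl group

We work in the completion $\prod_V\operatorname{End}(V)[[h]]$, where $V$ runs over the irreducible finite-dimensional $\mathfrak g$-modules.

**Proposition 5.2.** *For $D=I_\bullet$ or $D=I_i$, the Lusztig operator of $H_D$ is*
$$T_{w_D}=\tilde w_D\,q^{(C(\mathfrak h)-C(\mathfrak g_D))/2}.$$

*Proof.* Call the right side $T'$. The element $w_D$ preserves $\mathfrak l$ and negates both $\operatorname{ad}\mu$ and $\operatorname{ad}\nu$ on $\mathfrak g_D$. Hence conjugation by $\tilde w_D\otimes\tilde w_D$ exchanges $\mathsf J$ and $\mathsf J_{21}$. For $t=\tilde w_Dq^{-C(\mathfrak g_D)/2}$, this gives $\Delta_D(t)=(t\otimes t)\mathcal R$. It follows that $\Delta_D(T')=(T'\otimes T')S'$ with $S'$ unitriangular.

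By [Lu, Proposition 5.3.4], applied along a reduced word, we also have $\Delta_D(T_{w_D})=(T_{w_D}\otimes T_{w_D})S''$ with $S''$ unitriangular.

Both operators are fixed by $\omega$. For $T_j$ this follows from the defining formulas in [Lu, 5.2.1]. On vectors of weight $n$ they give $\omega(T_j)=(-q_j)^nT''_{j,-1}$, which equals $T_j$ by [Lu, 5.2.3].

Thus $u=T_{w_D}^{-1}T'\equiv1$ has weight zero, is fixed by $\omega$, and satisfies $S''\Delta_D(u)=(u\otimes u)S'$. Suppose $u=1+h^ny+\cdots$. Then $S'\equiv S''$ modulo $h^n$, and
$$\Delta(y)-y\otimes1-1\otimes y=h^{-n}(S'-S'')\big|_{h=0}.$$
The left side is symmetric. The right side has total weight zero and only negative weights in the second factor. Hence both vanish.

The primitive elements of $\prod_V\operatorname{End}V$ are the elements of $\mathfrak g$. So $y\in\mathfrak h$, and $\omega(y)=y$ forces $y=0$. ∎

Since $T_{w_{I_i}}=T_{r_i}T_{w_\bullet}$, in $H_{I_i}$ we obtain
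$$T_{r_i}=\tilde r_i\,q^{(C(\mathfrak l)-C(\mathfrak g_i))/2}.\tag{5.1}$$

## 6. Boundary monodromy

Put
$$Z=\tfrac12\big(C(\mathfrak m)-C(\mathfrak a)\big),\qquad g_D(\xi)=(\varepsilon\otimes1)G_D(\xi),\qquad\mathsf g_D=2^{-hZ}g_D(\mu).$$
The element $Z$ is central in $U\mathfrak l$, and $\mathsf g_D$ commutes with $\mathfrak m$.

### 6.1. Boundary monodromy: rank one

In this subsection $D=I_i$ and $k\in\{i,\tau i\}$. Write $\mathsf g=\mathsf g_D$ and
$$\mathcal B=\mathsf g\,U\mathfrak k_i[[h]]\,\mathsf g^{-1}\subset H_D.$$
This algebra contains $U_h\mathfrak m$.

**Lemma 6.1.** *We have $\Delta_D(\mathcal B)\subset\mathcal B\otimes H_D$.*

*Proof.* Apply $\varepsilon$ to the zeroth factor in Proposition 4.3, with $\xi=\mu$. The form defining $\Psi'$ then has the commuting residues $C(\mathfrak m)\otimes1$ and $\Omega_{\mathfrak m}\pm\Omega_{\mathfrak a}$. So $\Psi'$ becomes
$$2^{h(\Omega_{\mathfrak m}-\Omega_{\mathfrak a})}=\Delta(2^{hZ})\,(2^{-hZ}\otimes2^{-hZ}).$$
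As $\Delta(Z)$ commutes with $J_D(\mu)$, we obtain
$$J_D(\mu)\,\Delta(\mathsf g)\,\Psi_\varepsilon=(\mathsf g\otimes2^{-hZ})\,G_D(\mu).$$
Here $\Psi_\varepsilon$ is the image of $\Psi$, and it commutes with $\Delta(\mathfrak k_i)$.

Since $G_D(\mu)\in(U\mathfrak k_i\otimes U\mathfrak g_i)[[h]]$, conjugation by $J_D(\mu)$ takes $\Delta(\mathcal B)$ into $\mathcal B\otimes H_D$. The remaining factor $J_{I_\bullet}(\nu)$ of $\mathsf J_D$ lies in $U_h\mathfrak m\otimes U_h\mathfrak m$, so it preserves this algebra. ∎

**Lemma 6.2.** *There is $c\in\mathbb C[[h]]$ with $F_k+cY_k\in\mathcal B$.*

*Proof.* Define
$$\operatorname{pr}:H_D\to(U\mathfrak g_i/U\mathfrak k_i)[[h]],\qquad a\mapsto\mathsf g^{-1}a\,\mathsf g .$$
Its kernel is $\mathcal B$. We construct $c$ order by order, starting from $c=-\alpha_k(s)$.

Suppose that $F_k+cY_k=x+h^ny$, with $x\in\mathcal B$ and $n\ge1$. Apply $(\operatorname{pr}\otimes1)\Delta_D$, and use (2.1) and Lemma 6.1. For the constant term $y_0$ of $y$, this gives
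$$\Delta(y_0)-y_0\otimes1\in U\mathfrak k_i\otimes U\mathfrak g_i.$$
Identify $U\mathfrak g_i$ with $S\mathfrak g_i$ as coalgebras by symmetrization. The condition says in particular that all first derivatives of $y_0$ lie in $S\mathfrak k_i$. Hence $y_0\equiv p$ modulo $U\mathfrak k_i$, for a unique $p\in\mathfrak p\cap\mathfrak g_i$.

The automorphism $\chi=e^{\pi\mathbf i\operatorname{ad}\mu}$ commutes with $\theta$ and fixes $\mathsf g$. So $\operatorname{pr}$ commutes with $\chi$, as well as with $\operatorname{ad}\mathfrak t$. It follows that $\chi(p)=-p$ and that $p$ has $\mathfrak t$-weight $-\alpha_k|_{\mathfrak t}$.

The first condition gives $p=v-\theta v$ with $v\in\mathfrak g^{-\bar\alpha_i}$. The second then gives $v\in\mathbb Cf_k$. Modulo $\mathfrak k_i$, the element $p$ is therefore a multiple of $\theta f_k$.

Now $Y_k$ reduces to a nonzero multiple of $\theta f_k$. Changing $c$ by a multiple of $h^n$ thus removes the obstruction. ∎

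**Proposition 6.3.** *We have $B_k\in\mathcal B$, and*
$$\mathsf g\,\tilde r_i\,q^{C(\mathfrak m)-C(\mathfrak k_i)}\,\mathsf g^{-1}=\Upsilon_iT_{r_i}.$$

*Proof.* **Step 1: the Stokes matrix as an intertwiner.** Both $\theta$ and $\operatorname{Ad}\tilde r_i$ fix $C(\mathfrak k_i)$ and $Z$, and both negate $\operatorname{ad}\mu$ on $\mathfrak g_i$. Hence
$$\theta(\mathsf g)=\operatorname{Ad}\tilde r_i(\mathsf g)=2^{-hZ}g_D(-\mu).$$
Also $(\varepsilon\otimes1)A_0=Z+\frac12C(\mathfrak g_i)$. Proposition 4.2 with $\xi=-\mu$ gives
$$\mathsf g\,q^{-C(\mathfrak k_i)}\,\theta(\mathsf g)^{-1}=u\,q^{-Z-C(\mathfrak g_i)/2},\tag{6.1}$$
where $u-1$ has only positive $\mu$-weights.

Elements of $U\mathfrak k_i$ commute with $C(\mathfrak k_i)$ and are fixed by $\theta$. Therefore
$$x\,u=u\,\vartheta(x)\quad\text{for }x\in\mathcal B,\qquad\text{where }\vartheta=\operatorname{Ad}(q^{-Z})\circ\theta.\tag{6.2}$$
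In particular, $u$ commutes with $U_h\mathfrak m$.

**Step 2: the automorphism $\vartheta$.** Put $L=q^{(C(\mathfrak a)-C(\mathfrak t))/2}$. Proposition 5.2 for $I_\bullet$ gives
$$\vartheta=\operatorname{Ad}(L\,s\,T_{w_\bullet})\circ\tau\circ\omega .$$
The element $L$ acts on the weight $\lambda$ by $q^{-(\lambda,\theta\lambda)/2}$. So for $x$ of weight $\beta$,
$$LxL^{-1}=q^{-(\beta,\theta\beta)/2}\,xK_{\theta\beta}^{-1}.$$
We have $\omega(E_j)=-q_jF_j$ and $\omega(F_j)=-q_j^{-1}E_j$, and both $\tau$ and $\omega$ fix $T_{w_\bullet}$. Using $\theta\beta_k=-\alpha_k$, we compute
$$\vartheta(F_k)=-q_k^{-1}\alpha_{\tau k}(s)\,q^{(\alpha_k,\beta_k)/2}\,T_{w_\bullet}E_{\tau k}T_{w_\bullet}^{-1}K_k=\varsigma_{\tau k}K_kT_{w_\bullet}E_{\tau k}T_{w_\bullet}^{-1},$$
$$\vartheta(Y_k)=-q_k\,\alpha_k(s)^{-1}\,L\,F_kK_{\beta_k}L^{-1}=\varsigma_k^{-1}F_k.$$

Apply (6.2) to the element $F_k+cY_k$ of Lemma 6.2. The components of $\mu$-weight $-1$ give $F_k=c\,\vartheta(Y_k)$, so $c=\varsigma_k$. Thus $B_k\in\mathcal B$. Moreover, (6.2) for $x=B_k$ is exactly (2.2), with $u$ in place of $\Upsilon_i$.

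**Step 3: $u=\Upsilon_i$.** Let $V$ be a finite-dimensional $\mathfrak g$-module. The operator $u\Upsilon_i^{-1}-1$ on $V((h))$ commutes with $U_h\mathfrak m$, with both $B_k$, and with the center of $\mathfrak g_i$. It strictly raises the eigenvalues of $\mu$.

Suppose it is nonzero, and let $y\in\operatorname{End}V$ be its lowest coefficient. Then $y$ commutes with $\mathfrak k_i$ and with the center of $\mathfrak g_i$. The connected subgroup with Lie algebra $\mathfrak k_i$ contains an element acting on $\mathfrak a$ as $r_i$. This element negates $\mu$ modulo the center of $\mathfrak g_i$. Hence $y$ both strictly raises and strictly lowers the eigenvalues of $\mu$, which is impossible.

**Step 4: the monodromy.** By (6.1) and (5.1),
$$\mathsf g\,\tilde r_i\,q^{C(\mathfrak m)-C(\mathfrak k_i)}\,\mathsf g^{-1}=\mathsf g\,q^{-C(\mathfrak k_i)}\,\theta(\mathsf g)^{-1}\,\tilde r_i\,q^{C(\mathfrak m)}=u\,\tilde r_i\,q^{(C(\mathfrak l)-C(\mathfrak g_i))/2}=\Upsilon_iT_{r_i}.$$
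This completes the proof. ∎

### 6.2. Boundary monodromy: $\mathfrak k\subset\mathfrak g$

*Proof of Theorem 1.1(2).* Identify $H_I$ with $U_h\mathfrak g$ by Proposition 5.1, and put $\phi=\operatorname{Ad}\mathsf g_I$.

Apply $\varepsilon\otimes1$ to the first identity of Proposition 4.4. Since $Z$ commutes with $Q_i$, we get
$$\mathsf g_I\,P_i^{-1}=Q_i^{-1}\,\mathsf g_{I_i}\,g_I(\mu^i).$$
The element $g_I(\mu^i)$ commutes with $\mathfrak k_i$ and with $\tilde r_i$, because they centralize $\mu^i$. Hence
$$\phi(P_i^{-1}xP_i)=\iota_i\big(\mathsf g_{I_i}\,x\,\mathsf g_{I_i}^{-1}\big)\qquad\text{for }x\in U\mathfrak k_i[[h]]\text{ and for }x=\tilde r_i.\tag{6.3}$$

By (c) in Section 5.1, $\iota_i$ carries the elements $B_k$, $\Upsilon_i$ and $T_{r_i}$ for $H_{I_i}$ to those for $H_I$. So (3.1), (6.3) and Proposition 6.3 give $\phi(\sigma_i)=\mathbf T_i$.

The same results show that $\phi(U\mathfrak k[[h]])$ contains $U_h\mathfrak m$ and every $B_k$. Modulo $h$, these generate $U\mathfrak k$. By completeness, $\phi(U\mathfrak k[[h]])=U^\imath_h$. ∎

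*Remark 6.4.* Every irreducible $K$-module $X$ occurs in some finite-dimensional $\mathfrak g$-module $V$, and $\sigma_i\in\tilde r_i\,U\mathfrak k[[h]]$ preserves $X[[h]]$. Thus the theorem also identifies the monodromy on any finite-dimensional $K$-module with the action of the $\mathbf T_i$ on its quantum deformation.

## 7. Split pairs and numerical parameters

### 7.1. Split pairs

*Proof of Theorem 1.2.* Here
$$\mathfrak m=0,\qquad\mathfrak k_i=\mathbb Cb_i,\qquad\tilde r_i=\exp(\pi b_i/2),\qquad B_i=F_i-q_i^{-2}E_iK_i^{-1}.$$
By Proposition 6.3 and (6.3), we have $\phi^{-1}(B_i)=P_i^{-1}p(b_i)P_i$ for some $p\in\mathbb C[x][[h]]$ with $p\equiv x$.

On the $(m+1)$-dimensional module for the $i$-th copy of $U_h\mathfrak{sl}_2$, the eigenvalues of $B_i$ are $\mathbf iq_i^{-1/2}[n]_{q_i}$ for $n=m,m-2,\dots,-m$ [Koo]. Matching eigenvalues modulo $h$ gives
$$p(\mathbf in)=\mathbf iq_i^{-1/2}[n]_{q_i}$$
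for infinitely many integers $n$. In each order of $h$ both sides are polynomials in $n$, so they agree identically. This proves the formula for $B_i$.

On an arbitrary finite-dimensional $\mathfrak k$-module, define $\sigma_i$ using $\exp(\pi b_i/2)$, as in [BK]. The derivation of (3.1) applies unchanged. Since $C(\mathfrak k_i)=-\frac{d_i}2b_i^2$, it gives $\sigma_i=\mathbf i^{N_i}q_i^{-N_i^2/2}$.

The ιquantum Weyl group operator is a series in $B_i$, depending on a parity, which equals $\Upsilon_iT_i$ on finite-dimensional $U_h\mathfrak g$-modules [WZ25, Theorem B]. Every integer $n$ occurs in such a module. By Theorem 1.1(2), the value of the series at $B_i=\mathbf iq_i^{-1/2}[n]_{q_i}$ is $\mathbf i^nq_i^{-n^2/2}$. So it coincides with $\sigma_i$ on the integral eigenspaces of any module.

Finally, suppose the eigenvalues of the $b_i$ lie in $\mathbf i\mathbb Q$. By Lemma A.3, the $P_i$ are holomorphic and invertible off a discrete subset of $\mathbb Q\setminus\{0\}$. The ιSerre relations and the formula for $\sigma_i$ persist by analytic continuation. ∎

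### 7.2. Numerical parameters

*Proof of Theorem 1.1(3).* Call a matrix-valued function of $h$ *regular* if it is holomorphic off a discrete subset of $\mathbb Q$. By Lemma A.3, $\mathsf g_I^{\pm1}$ and $\mathcal R$ act on finite-dimensional modules by regular functions. We show that $E_j$ and $F_j$ also continue analytically.

Keep the notation of Proposition 5.1, with $D=I$, and put $E'_j=\ell_{10}K_{\varpi_j}$. Evaluate instead the first factor of $\mathcal R$ in the same module, take the entry from $v_1$ to $v_0$, and multiply it by $K_{\varpi_j-\alpha_j}$. Call the result $F_j'$. The identity $(1\otimes\Delta_I)\mathcal R=\mathcal R_{13}\mathcal R_{12}$ shows that $F'_j$ has the same form of coproduct as $F_j$. Thus
$$E_j'=\kappa E_j,\qquad F_j'=\kappa'F_j$$
for some scalars $\kappa,\kappa'\in\mathbb C[[h]]$. Both $E'_j$ and $F'_j$ act by regular functions on every module, and hence so do their images under $\omega$.

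Let $a$ be the coefficient of $v_0\otimes v_1$ in $\mathcal R(v_1\otimes v_0)$. Up to powers of $q$, we have $E_j'v_1=av_0$ and $F_j'v_0=av_1$. So $\kappa\kappa'$ is $a^2$ times a power of $q$.

By triangularity, $a$ is the trace of $\mathrm{flip}\circ\mathcal R$ on the span of $v_0\otimes v_1$ and $v_1\otimes v_0$. This operator is conjugate to $\mathrm{flip}\circ q^{-\Omega}$, so
$$a=q^{-(\varpi_j,\varpi_j)}(1-q_j^2).$$
In particular, $a^{-1}$ is regular. Now evaluate
$$\omega(E_j')=-q_j\frac{\kappa}{\kappa'}F_j',\qquad\omega(F_j')=-q_j^{-1}\frac{\kappa'}{\kappa}E_j'$$
on $v_0$ and $v_1$ respectively. We see that $(\kappa/\kappa')^{\pm1}$ are regular, and hence so are $\kappa^{\pm2}$.

It follows that $E_j$ and $F_j$ continue analytically from a neighborhood of $0$ along any path in $\mathbb C\setminus\mathbb Q$. At the endpoint they make $V$ a $U_q\mathfrak g$-module with the same character.

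The coefficients of $\Upsilon_i$ have no pole there. Indeed, they are determined recursively by Lusztig's skew derivations, which are jointly injective in positive degree when $q$ is not a root of unity. The identity $\mathsf g_I\sigma_i\mathsf g_I^{-1}=\Upsilon_iT_{r_i}$ therefore persists under continuation. ∎

## Appendix A. Technical lemmas

All estimates below hold separately in each order of $h$, and each coefficient takes values in a fixed finite-dimensional space. The exponent $N$ may depend on the order.

Suppose that the coefficient of $h^n$ in $f(R)$ is $p_n(\log R)+O(R^{-\epsilon})$, for a polynomial $p_n$ and some $\epsilon>0$. We then put
$$\operatorname{Lim}f=\sum_np_n(0)h^n.$$
This operation is multiplicative, and is unchanged if $R$ is replaced by a positive power of $R$.

Call a form on a family of paths *negligible* if its integrals over all subarcs are uniformly $O(R^{-\epsilon})$. For example, if $f\ge R$ is monotone and $c\ne0$ is real, then $e^{\mathbf icf}\,d\log f$ is negligible, by integration by parts.

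**Lemma A.1.** *Suppose that $\eta$ and $\eta'$ have total variation at most $L$ on a path, and that the integrals of $\eta-\eta'$ over subarcs are at most $\delta$. Then the coefficient of $h^n$ in $\operatorname{Hol}(\eta)-\operatorname{Hol}(\eta')$ is $O(\delta L^{n-1})$. In particular, if $L=O(\log R)$, a negligible change of the form does not affect $\operatorname{Lim}\operatorname{Hol}$.*

*Proof.* The difference of the iterated integrals is a sum of $n$ terms $\int\eta\cdots\eta\,(\eta-\eta')\,\eta'\cdots\eta'$. In each term, integrate first in the variable of $\eta-\eta'$. ∎

**Lemma A.2.** *Consider a horizontal segment from $z_0$ to $z_1$ in the closed upper half-plane, on which $|z|\ge r\ge2$. Uniformly in the segment,*
$$\operatorname{Hol}\big(A[\operatorname{Re}z]\,d\log z\big)=z_1^{hA_0}\big(1+O(r^{-1}\log^Nr)\big)z_0^{-hA_0}.$$
*Moreover, $G(\xi)$ exists. It is the limit of $b^{-hA_0}\operatorname{Hol}_{[a,b]}(A[z]\,d\log z)\,a^{hA}$ as $a\to0$ and $b\to\infty$.*

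*Proof.* Cut the segment into pieces on which $\rho\le|z|\le2\rho$, with $\rho=2^kr$. There are at most two pieces for each $k$. On a piece, the total variation is bounded, and the oscillating terms have integrals $O(1/\rho)$.

By Lemma A.1, the transport along a piece differs by $O(1/\rho)$ from that of $A_0\,d\log z$. Conjugating by $z^{hA_0}$ multiplies this error by $O(\log^N\rho)$. The errors sum to $O(r^{-1}\log^Nr)$.

Near $0$ we have $A[z]=A+O(z)$, and the same argument gives an error $O(a|\log a|^N)$. These two estimates give the limit, with errors of the size required for $\operatorname{Lim}$. ∎

**Lemma A.3.** *Consider finite-dimensional modules on which $A$ and $A_0$ have rational eigenvalues. On them, $G(\xi)$ is the Taylor series at $h=0$ of an invertible holomorphic function, defined off a discrete subset of $\mathbb Q\setminus\{0\}$. The same holds for $J(\xi)$, and for $P_i$ when its residue has rational eigenvalues.*

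The hypothesis holds whenever the modules come from $\mathbf G$ or $K$, since the operators involved are combinations of commuting Casimir elements.

*Proof.* Remove those $h$ for which $h\operatorname{ad}A$ or $h\operatorname{ad}A_0$ has a nonzero integer eigenvalue. After the substitution $Y\mapsto(1\otimes e^{-\mathbf iz\xi})Y$, the equation defining $G$ is
$$\frac{dY}{dz}=\Big(-\mathbf i\,(1\otimes\xi)+\frac{hA}z\Big)Y.$$
The recursions for its formal solutions at $0$ and $\infty$ require only the inverses of $m\pm h\operatorname{ad}A$ and $m\pm h\operatorname{ad}A_0$, for integers $m\ge1$. Truncating these solutions gives gauge transformations which are holomorphic in $h$. For any prescribed $n$, they reduce the coefficient to
$$\frac{hA}z+O(z^n)\ \text{ at }0,\qquad-\mathbf i\,(1\otimes\xi)+\frac{hA_0}z+O(z^{-n})\ \text{ at }\infty.$$

Take $n$ large in terms of $|h|$. The remainders are then integrable along the positive axis, even after conjugation by $z^{hA}$ and by $e^{-\mathbf iz(1\otimes\xi)}z^{hA_0}$ respectively. Thus the limit in Lemma A.2, with these gauge factors inserted, converges locally uniformly to an invertible matrix.

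For small $|h|$ the gauge factors do not change the limit, so its Taylor series is $G(\xi)$. For $P_i$, only the argument at the regular singular point is needed. ∎

## References

[AV] A. Appel and B. Vlaar, *Universal K-matrices for quantum Kac–Moody algebras*, arXiv:2007.09218.

[BK] E. Bodish and A. Kalmykov, *Orthogonal Howe duality and dynamical (split) symmetric pairs*, arXiv:2405.08126.

[BM] E. Bodish and I. Motorin, *A Kohno–Drinfeld theorem for ιquantum Weyl groups*, arXiv:2608.06473.

[Bo] P. Boalch, *G-bundles, isomonodromy, and quantum Weyl groups*, Int. Math. Res. Not. (2002).

[Br] E. Brieskorn, *Die Fundamentalgruppe des Raumes der regulären Orbits einer endlichen komplexen Spiegelungsgruppe*, Invent. Math. 12 (1971).

[DNTY] K. De Commer, S. Neshveyev, L. Tuset and M. Yamashita, *Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik–Zamolodchikov equations and Letzter–Kolb coideals*, arXiv:2009.06018.

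[Dr] V. Drinfeld, *Quasi-Hopf algebras*, Leningrad Math. J. 1 (1990).

[EE] B. Enriquez and P. Etingof, *Quantization of classical dynamical r-matrices with nonabelian base*, Comm. Math. Phys. 254 (2005).

[Ja] J. C. Jantzen, *Lectures on Quantum Groups*, Amer. Math. Soc., 1996.

[Ko] S. Kolb, *Quantum symmetric Kac–Moody pairs*, Adv. Math. 267 (2014).

[Koo] T. Koornwinder, *Askey–Wilson polynomials as zonal spherical functions on the SU(2) quantum group*, SIAM J. Math. Anal. 24 (1993).

[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[TL02] V. Toledano Laredo, *A Kohno–Drinfeld theorem for quantum Weyl groups*, Duke Math. J. 112 (2002).

[TL16] V. Toledano Laredo, *Quasi-Coxeter quasitriangular quasibialgebras and the Casimir connection*, arXiv:1601.04076.

[TLX] V. Toledano Laredo and X. Xu, *Stokes phenomena, Poisson–Lie groups and quantum groups*, Adv. Math. 429 (2023).

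[WZ23] W. Wang and W. Zhang, *An intrinsic approach to relative braid group symmetries on ιquantum groups*, arXiv:2201.01803.

[WZ25] W. Wang and W. Zhang, *Relative braid group symmetries on modified iquantum groups and their modules*, arXiv:2508.12041.

[Xu1] X. Xu, *Stokes phenomenon and reflection equations*, arXiv:2006.03393.

[Xu2] X. Xu, *Representations of quantum groups arising from Stokes phenomenon*, arXiv:2012.15673.
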